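# Semicircle law, conductivity and delocalization in high Landau levels broadened by a white-noise potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a charged particle in the plane, subject to a perpendicular constant magnetic field and a delta-correlated Gaussian random potential, and restricted to the $l$th Landau level. We prove that the self-consistent Born approximation of Ando and Uemura becomes exact in the interior of the band as $l\to\infty$. The restricted density of states converges to the semi-elliptic density, locally uniformly and without smoothing in the energy. The Kubo–Greenwood conductivity is asymptotic to $\frac{2l+1}{\pi}(1-E^2/4)\,e^2/h$ for energy resolutions down to a stretched exponential in $l$. On tori of stretched-exponential size, waves spread diffusively and all eigenfunctions in the interior of the band are delocalized.

## I. Introduction

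The standard one-particle model of the integer quantum Hall effect is a charged particle in the plane, in a perpendicular magnetic field of strength $B$ and a random potential $V$. If the disorder is weak compared with the spacing of the Landau levels, one studies the restricted operators $P_lVP_l$, where $P_l$ projects onto the $l$th level.

Short-range impurities are modeled by the Gaussian potential with covariance $\alpha^2\delta(x-y)$. By rescaling lengths and energies we take $B=2\pi$ and $\alpha=1$. Each level then has one state per unit area, and its density of states $w_l$ has unit variance. The projection has the kernel

$$P_l(x,y)=e^{i\pi(x_2y_1-x_1y_2)}\,\ell_l(\pi|x-y|^2),\qquad \ell_l(\xi):=e^{-\xi/2}\mathrm L_l(\xi),$$

where $\mathrm L_l$ is the Laguerre polynomial. The index $l$ is the only parameter left.

In 1974 Ando and Uemura [1] treated this model in the self-consistent Born approximation. For $|E|<2$ they obtained the following density of states and longitudinal conductivity, the latter in units of $e^2/h$:

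$$w(E)=\frac1{2\pi}\sqrt{4-E^2},\qquad \sigma(E)=\frac{2l+1}{\pi}\Big(1-\frac{E^2}4\Big).\tag{1}$$

Wegner's exact formula [2] shows that the first expression is wrong for $l=0$. Benedict and Chalker [3] and Salomon [4] found that the neglected diagrams vanish order by order as $l\to\infty$. Such arguments control fixed moments, but neither the density at a given energy nor transport at long times. Moreover, the second expression cannot be expected to hold at all scales. Scaling theory predicts localization away from the band center, on a length whose logarithm is of order $l^2$ [5]. The natural conjecture is that (1) holds over an exponentially large range of scales.

The rigorous results are much weaker. Hupfer, Leschke and Warzel [6] proved that $w_l$ exists and is bounded, but their bound diverges like $l^{1/4}$ for white noise. Localization is known near the edges of Landau bands for lattice-based random potentials [7]. For potentials of alloy type, Germinet, Klein and Schenker [8] and Germinet, Klein and Mandy [9] proved dynamical delocalization at one or more energies in a band. Their topological argument does not give the size of the conductivity.

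The present paper proves both formulas in (1). The first holds at real energies in the infinite system. The second holds for energy resolutions down to $\exp(-l^{1/200}/5)$. Both follow from estimates on the Green function on tori with side up to $\exp(l^{1/200})$, which also give diffusion and delocalization.

The closest earlier results concern models without a magnetic field. Quantum diffusion in the weakly disordered Anderson model was proved up to times somewhat beyond the kinetic time in [10, 11]. Pointwise semicircle laws for band matrices were obtained by supersymmetry in [12]. Following [13], delocalization of two-dimensional band matrices was proved in [14] for systems of size polynomial in the band width. Those matrices have independent entries, whereas the entries of $P_lVP_l$ are strongly dependent. The preprints [15, 16] determine the spectral type of lattice Anderson models with time-reversal symmetry.

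We switch the disorder on by a Brownian motion and move the energy along a characteristic, as in [17, 13, 14]. Instead of a hierarchy of resolvent products, we follow the Dirichlet form with kernel $|G(x,y)|^2$. A Dirichlet form of squared scattering amplitudes is also central in [15], where time-reversal symmetry gives a monotonicity that is absent here. We use instead an exact evolution equation whose error terms are small relative to the form itself (Lemma 3). To reach real energies we combine the one-parameter decomposition of [6] with a complex translation of the potential, a device known from [18].

## II. The density of states and the conductivity of a high Landau level

### A. The restricted random Landau Hamiltonian and its thermodynamic limit

Throughout, $\kappa\in\,]0,1[$ is fixed, $l$ is sufficiently large depending on $\kappa$, and

$$\lambda:=l^{1/200}.$$

The positive constants $c$, $C$ and those implicit in $O(\cdot)$ depend only on $\kappa$.

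The probability density $S(x):=|P_l(x,0)|^2$ has second moment $4\mathsf D$, where $\mathsf D:=(2l+1)/4\pi$. Its Fourier transform is $\hat S(k)=\ell_l(|k|^2/4\pi)^2$; see Sec. I of [6].

**Lemma 1.** *One has $|P_l(x,y)|\le Ce^{-|x-y|/\sqrt l}$ for all $x,y$, and $|P_l(x,y)|\le Ce^{-c|x-y|^2}$ if $|x-y|\ge2\sqrt l$. Moreover,*

$$\int S^2\le C\frac{\log l}{l},\qquad c\min(1,l|k|^2)\le1-\hat S(k)\le\mathsf D|k|^2,\qquad 1-\hat S(k)=\mathsf D|k|^2\big(1+O(l|k|^2)\big).$$

**Proof.** Put $n=4l+2$. The classical bounds on Laguerre functions (Lemma 1.5.3 in [19]) state that

$$|\ell_l(\xi)|\le C\begin{cases}\min\big(1,(n\xi)^{-1/4}\big),&\xi\le n/2,\\ n^{-1/4}\big(n^{1/3}+|n-\xi|\big)^{-1/4},&n/2\le\xi\le3n/2,\\ e^{-c\xi},&\xi\ge3n/2.\end{cases}$$

They give the bounds on $P_l$ and on $\int S^2=\int_0^\infty\ell_l^4$. They also show that $\hat S(k)\le1/2$ for $l|k|^2\ge C$. The lower bound on $1-\hat S$ for smaller $k$ follows from $1-\hat S(jk)\le j^2(1-\hat S(k))$, $j\in\mathbb N$. The other two claims follow by Taylor expansion, since the fourth moment of $S$ is $O(l^2)$. ∎

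Let $L\ge l$ be an even integer and $\mathbb T:=\mathbb R^2/L\mathbb Z^2$. We write $|x-y|$ also for the distance on $\mathbb T$. With magnetic periodic boundary conditions, the $l$th Landau level is the range of the projection $P$ of rank $L^2$ with kernel

$$P(x,y):=\sum_{n\in L\mathbb Z^2}e^{i\pi(n_1x_2-n_2x_1)}P_l(x-n,y).$$

We call errors of size $O(e^{-cL^2})$ *negligible*. By Lemma 1, $P(x,x)=1$ and $|P(x,y)|^2=S(x-y)$ up to negligible errors, where $S$ is now periodized. Every $\varphi\in\operatorname{Ran}P$ satisfies $|\varphi|+|\nabla\varphi|\le L^C\|\varphi\|_2$ on a fundamental square.

Let $W$ be white noise on $\mathbb T$. The *restricted random Landau Hamiltonian* and its Green function are

$$H(x,y):=\int_{\mathbb T}P(x,a)P(a,y)\,W(da),\qquad G(z):=P(H-z)^{-1}P,\qquad z=E+i\eta,\quad\eta>0.$$

Let $\nu_{l,L}$ be the expected empirical distribution of the eigenvalues of $H$ on $\operatorname{Ran}P$. Write $\mathbb E_L$ for the expectation combined with the average over $x\in\mathbb T$, and put

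$$a_L(z):=\mathbb E_L\,G(x,x),\qquad b_L(z):=\mathbb E_L|G(x,x)|^2,\qquad \sigma_L(z):=\eta^2\,\mathbb E_L\int|x-y|^2|G(x,y)|^2dy.$$

Here $a_L$ is the Stieltjes transform of $\nu_{l,L}$. The quantity $\sigma_L$ is the Kubo–Greenwood conductivity at energy resolution $\eta$, in units of $e^2/h$; compare [20].

**Proposition 1.** *As $L\to\infty$, the measures $\nu_{l,L}$ converge weakly to a probability measure $\nu_l$, and $a_L(z)$, $b_L(z)$, $\sigma_L(z)$ converge. Suppose that $e^{-\lambda}\le\eta\le1$ and $L\ge4R$, where $R:=(l/\eta)^4$. Then these three quantities differ from their limits by at most $e^{-l/2}$, and the region $|x-y|>R$ contributes at most $e^{-l/2}$ to $\sigma_L(z)$.*

The proof is given in Sec. III B. It shows that the moments of $\nu_l$ are given by Wick's rule in the plane. Thus $\nu_l$ is the restricted density-of-states measure of [6] in the delta-correlated limit. We denote its density by $w_l$, and the limit of $\sigma_L(z)$ by $\sigma^{(l)}(z)$.

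### B. The formulas of Ando and Uemura

**Theorem 1.** *For all sufficiently large $l$ the following holds.*

*(1) For Lebesgue-almost all $E$ with $|E|\le2-\kappa$,*

$$\Big|w_l(E)-\frac1{2\pi}\sqrt{4-E^2}\Big|\le Cl^{-1/3}.$$

*(2) For all $|E|\le2-\kappa$ and $\exp(-l^{1/200}/5)\le\eta\le1$,*

$$\sigma^{(l)}(E+i\eta)=\frac{2l+1}{\pi}\Big(1-\frac{E^2}4+O(l^{-1/5}+\eta)\Big).$$

**Remarks.** (1) Since $\kappa$ is arbitrary and both measures have mass one, $\nu_l$ converges to the semicircle law in total variation on the whole real line.

(2) Let $M(s)$ be the thermodynamic limit of the mean-square displacement $\mathbb E_L\int|x-y|^2|(Pe^{-isH}P)(x,y)|^2dy$. Plancherel's theorem and Fatou's lemma give

$$2\eta\int_0^\infty e^{-2\eta s}M(s)\,ds\ge\frac1{\pi\eta}\int\sigma^{(l)}(E+i\eta)\,dE\ge\frac{cl}{\eta}$$

for $\exp(-l^{1/200}/5)\le\eta\le c$. Any dynamical localization length in the plane is therefore at least a stretched exponential in $l$.

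(3) We do not obtain pointwise estimates at or beyond the band edges $\pm2$. We make no claim about the conductivity as $\eta\downarrow0$ at fixed $l$. The exponents have not been optimized.

### C. Diffusion and delocalization in large samples

Let $m=m(z)$ be the solution of $m^2+zm+1=0$ with $\operatorname{Im}m>0$. It is the Stieltjes transform of the semicircle law. For $|E|\le2-\kappa$ and $0<\eta\le1$,

$$\operatorname{Im}m\ge c,\qquad c\eta\le1-|m|^2=\frac{\eta|m|^2}{\operatorname{Im}m}\le C\eta.\tag{2}$$

We compare $|G|^2$ with the probability density

$$p_z:=(1-|m|^2)\sum_{n\ge0}|m|^{2n}S^{*(n+1)}$$

on $\mathbb T$. It describes a random walk with step distribution $S$, stopped after a geometric number of steps with mean of order $1/\eta$.

**Theorem 2.** *Let $l\le L\le\exp(l^{1/200})$, $|E|\le2-\kappa$ and $l/L^2\le\eta\le1$. Let $\phi$ be a real function on $\mathbb T$ with $\|\phi\|_\infty\le1$ and $\|\nabla\phi\|_2\le1$. For sufficiently large $l$, the following statements hold with probability at least $1-\exp(-l^{1/100})$.*

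*(1) For all $x,y$, one has $|G(x,y)-mP(x,y)|\le l^{-1/3}$.*

*(2) For every real $f\in L^2(\mathbb T)$ there is a number $\theta$ with $|\theta|\le l^{-1/5}$ such that*

$$\eta\iint|G(x,y)|^2(f(x)-f(y))^2=(1+\theta)\operatorname{Im}m\iint p_z(x-y)(f(x)-f(y))^2.$$

*(3) For all $x$,*

$$\Big|\eta\int|G(x,y)|^2\phi(y)\,dy-\operatorname{Im}m\,(p_z*\phi)(x)\Big|\le l^{-1/6}.$$

*(4) Every normalized eigenfunction $\varphi\in\operatorname{Ran}P$ of $H$ with eigenvalue in $[-2+\kappa,2-\kappa]$ satisfies $\|\varphi\|_\infty^2\le3l/L^2$.*

**Remark.** The conditions on $\phi$ are scale invariant. Part (3) therefore describes the spreading on every length scale, including the diffusion length $\sqrt{l/\eta}$. Part (4) says that each eigenfunction occupies an area of at least $L^2/3l$, although $L$ may exceed every power of $l$.

## III. Proof of the formulas of Ando and Uemura

The proof of Theorem 1 rests on Proposition 1 and Theorem 2. They are proved in Sec. III B and Sec. IV, and we take them for granted in the next subsection.

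### A. From large samples to the plane

**Proof of Theorem 1.** We begin with part (2). Choose an even $L$ with $lR\le L\le lR+2$. Then $L\le e^\lambda$, so Theorem 2 applies.

Put $q:=2\pi/L$ and sum Theorem 2(2) over the four functions $q^{-1}\cos(qx_j)$ and $q^{-1}\sin(qx_j)$, $j=1,2$. The resulting weight $2q^{-2}\sum_j(1-\cos q(x_j-y_j))$ is at most $|x-y|^2$. It equals $|x-y|^2(1+O(l^{-2}))$ for $|x-y|\le R$. The exceptional event contributes at most $L^2e^{-\lambda^2}$ to $\sigma_L$. By Proposition 1,

$$\sigma^{(l)}(z)=\big(1+O(l^{-1/5})\big)\,4\eta\operatorname{Im}m\;\frac{1-\hat p_z(q,0)}{q^2}+O(1).$$

Since $1-\hat p_z=(1-\hat S)/(1-|m|^2\hat S)$, Lemma 1 and (2) give

$$\sigma^{(l)}(z)=4\mathsf D\Big(\frac{(\operatorname{Im}m)^2}{|m|^2}+O(l^{-1/5})\Big).$$

This proves part (2), because $(\operatorname{Im}m)^2/|m|^2=1-E^2/4+O(\eta)$.

For part (1), put $\Gamma:=l^{-2}$, let $0<\eta\le\Gamma$, and abbreviate $G:=G(z+i\Gamma)$. Theorem 2(1), the preceding computation and Proposition 1 show that, for *all* sufficiently large $L$,

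$$\mathbb E_L|G(x,x)-m(z+i\Gamma)|^2\le Cl^{-2/3},\qquad\sigma_L(z+i\Gamma)\le Cl.\tag{3}$$

Fix $x$ and put

$$v(y):=\frac{\Gamma}{1+\Gamma^2|x-y|^2},\qquad s:=\|v\|_2\le\sqrt\pi.$$

The variable $\xi:=s^{-1}\int v\,dW$ is standard Gaussian and independent of $H-\xi s^{-1}PvP$. As a function of $\xi$, the resolvent at $z$ is bounded and holomorphic in the lower half-plane. Translating the contour by $-is$ gives

$$\mathbb E\,G(z)(x,x)=\mathbb E\big[e^{is\xi+s^2/2}\,G'(x,x)\big],\qquad G':=P(H-z-iPvP)^{-1}P.\tag{4}$$

The weight in (4) has mean one and modulus at most $e^{\pi/2}$.

We have $G'-G=iG(v-\Gamma)G'$ and $(\Gamma-v)^2/v\le\Gamma^3|x-y|^2$. Moreover,

$$\int v(y)|G'(y,x)|^2dy\le\operatorname{Im}G'(x,x).$$

The Cauchy–Schwarz inequality therefore yields

$$|G'(x,x)-G(x,x)|^2\le\beta\,|G'(x,x)|,\qquad\beta:=\Gamma^3\int|x-y|^2|G(x,y)|^2dy.$$

Hence $|G'(x,x)-G(x,x)|\le\beta+\sqrt{\beta|G(x,x)|}$. By (3), $\mathbb E_L\beta\le Cl\Gamma=C/l$. Inserting these bounds and (3) into (4), we obtain

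$$|a_L(E+i\eta)-m(E+i0)|\le Cl^{-1/3}.$$

The constant is independent of $L$ and $\eta$. Letting first $L\to\infty$ and then $\eta\downarrow0$ proves part (1) by Stieltjes inversion. ∎

### B. The thermodynamic limit

**Proof of Proposition 1.** Put $U_s:=Pe^{-isH}P$, so that $G(z)=i\int_0^\infty e^{izs}U_s\,ds$. It suffices to study

$$\mathbb E_LU_s(x,x),\qquad\mathbb E_L\,U_s(x,x)\overline{U_{s'}(x,x)},\qquad\mathbb E_L\int|x-y|^2U_s(x,y)\overline{U_{s'}(x,y)}\,dy.\tag{5}$$

The first two quantities are bounded by $C$. For the third we use

$$[f,U_s]=[f,P]U_s+U_s[f,P]+[PfP,U_s],\qquad\|[PfP,U_s]\|_{\rm HS}\le|s|\,\|[PfP,H]\|_{\rm HS}.$$

Subtracting $f(a)$ from $f$ in the contribution of $W(da)$ shows that $\mathbb E\|[PfP,H]\|_{\rm HS}^2\le C\|[f,P]\|_{\rm HS}^2$. The choice $f=q^{-1}e^{iqx_j}$ with $q=2\pi/L$ then bounds the third quantity by $Cl(1+|s|)(1+|s'|)$, uniformly in $L$. The same bound holds if the integral is restricted to $|x-y|>R$.

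Now expand the exponentials in (5) and apply Wick's rule. A term of total order $2p$ is a sum over $(2p-1)!!$ pairings. Each pairing gives an integral of a gauge-invariant product of kernels $P$ along the edges of a connected graph. Its vertices are $x$, possibly $y$, and $p$ further points.

On a spanning tree we use $|P(a,b)|\le Ce^{-|a-b|/\sqrt l}$, and on the other edges $|P|\le C$. The integral, including the weight $|x-y|^2$, is then at most $(Cl)^{p+2}$. Configurations with a vertex at distance more than $\rho$ from $x$ contribute at most $(Cl)^{p+2}e^{-\rho/(4\sqrt l)}$. If $\rho\le L/4$, the remaining configurations lift to the plane, where $P$ may be replaced by $P_l$ with a negligible error.

Summing the series, we find that each quantity in (5) differs from its planar Wick series by at most

$$\exp\big(Cl(1+s^2+s'^2)-c\rho/\sqrt l\big).\tag{6}$$

The same expression bounds the contribution of $|x-y|>\rho$. Taking $\rho=L/4\to\infty$ proves all the convergence statements, by Lévy's continuity theorem and dominated convergence.

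For the quantitative claims take $\rho=R$. If $s,s'\le l/\eta$, then (6) is at most $e^{-l^3}$. Larger times contribute at most $Cl^2\eta^{-4}e^{-l}$, by the uniform bounds above. ∎

## IV. Proof of diffusion and delocalization

We deduce Theorem 2 from five estimates along a Brownian flow (Proposition 2). Their proof requires a martingale inequality (Lemma 2) and an evolution equation for a Dirichlet form (Lemma 3).

Kernels are identified with operators on $L^2(\mathbb T)$, and functions with multiplication operators. Products of kernels denote compositions, $A^\top$ is the transposed kernel, and $\|\cdot\|$ is the operator norm on $L^2(\mathbb T)$.

### A. The flow and the five estimates

Put $\zeta:=m/|m|$ and $t_*:=|m|^2$. Let $W_t$ be a cylindrical Brownian motion on the real space $L^2(\mathbb T)$, and let $H_t$ be the corresponding Hamiltonian. For $0\le t\le t_*$ define

$$u=u_t:=1-t,\qquad z_t:=-\zeta^{-1}-t\zeta,\qquad G=G_t:=P(H_t-z_t)^{-1}P.$$

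Then $G_0=\zeta P$ and $\operatorname{Im}z_t=u\operatorname{Im}\zeta$. Since $z_{t_*}=\sqrt{t_*}\,z$, the operator $\sqrt{t_*}\,G_{t_*}$ has the law of $G(z)$. By (2), $u\ge cl/L^2$, so that $\int_0^{t_*}dt/u\le C\lambda$.

We introduce

$$\delta(x):=G(x,x)-\zeta,\qquad\varepsilon:=\frac{\operatorname{Im}\delta}{\operatorname{Im}\zeta},\qquad T(x,y):=|G(x,y)|^2,\qquad T^+(x,y):=G(x,y)G(y,x).$$

Itô's formula gives

$$dG=G\,Y\,G,\qquad Y:=\delta\,dt-dW_t,\tag{7}$$

$$dT(x,y)=T^2(x,y)\,dt+2\operatorname{Re}\big[G(x,y)\overline{(GYG)(x,y)}\big].\tag{8}$$

The resolvent identity $GG^*=G^*G=(G-G^*)/(2iu\operatorname{Im}\zeta)$ gives

$$\int T(x,y)\,dy=\int T(y,x)\,dy=\frac{1+\varepsilon(x)}u.\tag{9}$$

Hence the operator $\mathcal L:=u(1+\varepsilon)-u^2T$ and its transpose annihilate constants. For real $f,g$,

$$\langle f,\mathcal Lg\rangle=u^2\iint T(x,y)f(x)(g(x)-g(y)),\qquad\langle f,\mathcal Lf\rangle=\frac{u^2}2\|[f,G]\|_{\rm HS}^2.\tag{10}$$

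Regard $S$ as a convolution operator. The deterministic counterparts of $T$, $T^+$ and $\mathcal L$ are

$$\Theta:=S(1-tS)^{-1},\qquad\Theta^+:=\zeta^2S(1-t\zeta^2S)^{-1},\qquad\mathcal K:=u-u^2\Theta.$$

They satisfy $\dot\Theta=\Theta^2$, $\dot\Theta^+=(\Theta^+)^2$ and $\dot{\mathcal K}=-u^{-2}\mathcal K^2$. For $k\ne0$, the Fourier multiplier of $\mathcal K$ obeys

$$\hat{\mathcal K}(k)^{-1}=(1-\hat S(k))^{-1}-1+u^{-1},\qquad c\min(u,l|k|^2)\le\hat{\mathcal K}(k)\le\min(u,\mathsf D|k|^2).\tag{11}$$

We have $\|\Theta^+\|\le C$, because $|1-s\zeta^2|\ge\operatorname{Im}\zeta$ for $0\le s\le1$. Lemma 1 and the bound $u\ge cl/L^2$ give

$$\|\Theta(x,\cdot)\|_2^2\le C\frac{\log l}l+\frac C{L^2}\sum_{k}(u+l|k|^2)^{-2}\le C\frac{\log l}{lu},\tag{12}$$

where $k$ runs over $(2\pi/L)\mathbb Z^2$.

Let $f$ have mean zero and $\langle f,\mathcal Kf\rangle\le1$. Write $f=f^<+f^>$, where $f^<$ contains the modes with $l|k|^2\le u$. Since $L^{-2}\sum_{0<|k|\le1}|k|^{-2}\le C\lambda$, the bounds (11) imply

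$$\|f^<\|_\infty^2\le C\lambda/l,\qquad\|f^>\|_2^2\le C/u,\qquad\|f\|_2\le CL.\tag{13}$$

For an operator $A$, put $\tilde A:=\mathcal K^{-1/2}A\mathcal K^{-1/2}$, compressed to functions of mean zero. Finally, let $\Delta:=\mathcal L-\mathcal K$ and $\rho_t:=l^{1/20}\sqrt{l/u}$.

**Proposition 2.** *With probability at least $1-e^{-\lambda^3}$, the following holds for all $t\le t_*$ and all $x,y$:*

$$|G(x,y)-\zeta P(x,y)|\le l^{-1/3},\tag{A1}$$

$$u\big(\|G(x,\cdot)\|_4^4+\|G(\cdot,x)\|_4^4\big)\le\mu:=l^{-19/20},\tag{A2}$$

$$\|\tilde\Delta\|\le l^{-1/5},\tag{A3}$$

$$u\|T^+-\Theta^+\|\le l^{-1/5},\tag{A4}$$

$$u\int_{|x-y|>\rho_t}\big(T(x,y)+T(y,x)\big)\,dy\le l^{-1/20}.\tag{A5}$$

*On the same event, the function $\phi$ of Theorem 2 satisfies $u\|(T-\Theta)\phi\|_\infty\le l^{-1/6}$ at $t=t_*$.*

**Proof of Theorem 2.** At $t=t_*$, the kernel $u\Theta$ is $p_z$, and $\eta|G(z)(x,y)|^2$ corresponds to $\operatorname{Im}m\cdot uT(x,y)$. Parts (1)–(3) thus follow from (A1), from (A3) and (10), and from the last assertion of Proposition 2.

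For part (4), take $\eta=l/L^2$ and apply (A1) to an $\eta$-dense set of at most $L^2$ energies. If the eigenvalue of $\varphi$ is within $\eta$ of such an energy $E$, then

$$|\varphi(x)|^2\le2\eta\operatorname{Im}G(E+i\eta)(x,x)\le3\eta.\qquad∎$$

### B. A martingale inequality

The next lemma is a standard matrix concentration inequality; compare [21]. We include the short proof.

**Lemma 2.** *Let $M_t=\int_0^t\int X_{s,a}\,dW_s(da)$ be a continuous local martingale of $d\times d$ matrices, and put*

$$v_t:=\int_0^t\max\Big(\Big\|\int X_{s,a}X_{s,a}^*\,da\Big\|,\Big\|\int X_{s,a}^*X_{s,a}\,da\Big\|\Big)ds.$$

*Outside an event of probability $C\lambda d\,e^{-\lambda^4/2}$, one has*

$$\|M_t\|\le\lambda^2\sqrt{2v_t+L^{-10}}\qquad\text{for all }t\text{ with }v_t\le L^{10}.$$

**Proof.** Let $\hat M$ be the Hermitian matrix with off-diagonal blocks $M$ and $M^*$. For Hermitian $X$, positive $A$ and $0\le r\le1$, one has $\operatorname{Tr}(XA^rXA^{1-r})\le\operatorname{Tr}(X^2A)$. By Itô's formula, $e^{-\theta^2v_t/2}\operatorname{Tr}e^{\theta\hat M_t}$ is therefore a nonnegative supermartingale.

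Take $\theta=\lambda^2/\sqrt v$. The probability that $\|M_t\|\ge\lambda^2\sqrt v$ at some time with $v_t\le v$ is then at most $2de^{-\lambda^4/2}$. Sum this over the values $v=2^jL^{-10}\le2L^{10}$, $j\ge0$. ∎

### C. The evolution of the Dirichlet form

Equation (8) suggests that an error in $T$ is amplified by a factor $1/u$ at long wavelengths. The next identity prevents this: its drift error contains one commutator for each test function.

**Lemma 3.** *One has*

$$d\mathcal L=-u^{-2}\mathcal L^2\,dt+\mathcal R\,dt-\int X_a\,dW_t(da),$$

*where, for real $f,g$,*

$$\langle f,\mathcal Rg\rangle=u\operatorname{Tr}\big(\varepsilon[f,G]^*[g,G]\big)+2u^2\operatorname{Re}\operatorname{Tr}\big(\bar\delta\,[f,G]^*[g,G]G^*\big),$$

$$\langle f,X_ag\rangle=2u^2\operatorname{Re}\big(G^*f[g,G]G^*\big)(a,a)=2u^2\operatorname{Re}\big(Gg[f,G^*]G\big)(a,a).$$

**Proof.** We differentiate the first formula in (10), using (8). The factor $u^2$ contributes $-2u^{-1}\langle f,\mathcal Lg\rangle\,dt$.

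In the contribution of $T^2(x,y)=\int T(x,a)T(a,y)\,da$, write

$$g(x)-g(y)=(g(x)-g(a))+(g(a)-g(y)).$$

By (9), that contribution is $dt$ times

$$u\iint T(x,a)(1+\varepsilon(a))f(x)(g(x)-g(a))+\langle T^\top f,\mathcal Lg\rangle.$$

In the term containing $\varepsilon(a)$, write $f(x)=(f(x)-f(a))+f(a)$. In the last term, insert $T^\top=u^{-1}(1+\varepsilon)-u^{-2}\mathcal L^\top$. Together with the derivative of $u^2$, this gives $dt$ times

$$-u^{-2}\langle f,\mathcal L^2g\rangle+u\operatorname{Tr}\big(\varepsilon[f,G]^*[g,G]\big)+u^{-1}\langle\varepsilon f,(\mathcal L-\mathcal L^\top)g\rangle.\tag{14}$$

The remaining term of (8) contributes

$$2u^2\operatorname{Re}\int\bar Y(a)\big(G^*f[g,G]G^*\big)(a,a)\,da.$$

Its martingale part gives the first formula for $X_a$. The second formula follows because $\mathcal L^\top$ is obtained from $\mathcal L$ by replacing $G$ with $G^*$.

In the drift part, write $G^*f=[f,G]^*+fG^*$. The first summand gives the second term of $\mathcal R$. For the other summand, the resolvent identity yields

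$$G^*[g,G]G^*=\frac{G^*gG-GgG^*}{2iu\operatorname{Im}\zeta}.$$

The diagonal of the numerator is $(T^\top-T)g=u^{-2}(\mathcal L-\mathcal L^\top)g$. This summand therefore contributes $-u^{-1}\langle\varepsilon f,(\mathcal L-\mathcal L^\top)g\rangle\,dt$, which cancels the last term of (14). ∎

### D. Closing the estimates

**Proof of Proposition 2.** Call $t'\in[0,t_*]$ *dyadic* if $u_{t'}=2^ju_{t_*}$ for an integer $j\ge0$. For each $t\le t_*$ there is a dyadic $t'\ge t$ with $u_t\le2u_{t'}$.

We apply Lemma 2 to the martingales named below, for all dyadic times and all points $x,y$ of a grid of mesh $L^{-C}$. The kernels and quadratic variations involved are Lipschitz with constants $L^C$, so a sufficiently fine grid gives the bounds at all points. The number of martingales and their dimensions are at most $L^C\le e^{C\lambda}$. The conclusions of Lemma 2 therefore hold simultaneously with probability at least $1-e^{-\lambda^3}$.

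We work on this event. The floor $L^{-10}$ in Lemma 2 is smaller than the bounds retained below, and we omit it.

By Lemma 1, (A1)–(A5) hold at $t=0$ with their right-hand sides halved. At that time $\delta$, $\tilde\Delta$, $T-\Theta$ and $T^+-\Theta^+$ are negligible. By continuity, it suffices to assume (A1)–(A5) on $[0,t]$ and to prove them at time $t$ with the right-hand sides halved.

The assumptions and (9) imply

$$\|\delta\|_\infty+\|\varepsilon\|_\infty\le Cl^{-1/3},\qquad\|G\|\le C/u,\qquad\|G(x,\cdot)\|_2^2\le2/u.$$

Since $\|h\|_4^2\le\|h\|_2\|h\|_\infty$, it follows that

$$\|Gh\|_4\le Cu^{-3/4}\|h\|_2.\tag{15}$$

The same bounds hold for $G^*$ and $G^\top$. Moreover,

$$T-\Theta=u^{-1}\varepsilon-u^{-2}\Delta,\qquad\text{so that}\qquad\|T-\Theta\|\le Cl^{-1/5}/u.\tag{16}$$

We will use the integrated form of (7),

$$G_t=\zeta P+M_t+\int_0^tG\delta G\,ds,\qquad|M_t(x,y)|^2\le C\lambda^4\int_0^tT^2(x,y)\,ds.\tag{17}$$

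The inequality is Lemma 2, applied to the scalar martingale $M_t(x,y)$.

*Step 1: the estimate (A2).* The function $h=T(x,\cdot)$ satisfies $\|h\|_1\le2/u$ and $\|h\|_2\le\sqrt{\mu/u}$. By (12) and (16),

$$\|T^2(x,\cdot)\|_2=\|T^\top h\|_2\le Cu^{-3/2}\Big(\sqrt{\frac{\log l}l}+l^{-1/5}\sqrt\mu\Big)\le Cu^{-3/2}\sqrt{\frac{\log l}l}.$$

Minkowski's inequality in (17) gives $\|M_t(x,\cdot)\|_4^2\le C\lambda^4\sqrt{\log l/(lu)}$. By (15), we also have $\|(G\delta G)(x,\cdot)\|_4\le Cl^{-1/3}u^{-5/4}$. Consequently,

$$u\|G_t(x,\cdot)\|_4^4\le C\lambda^8\frac{\log l}l+Cl^{-4/3}=o(\mu).$$

The columns are treated in the same way.

*Step 2: the estimate (A3).* Let $t'\ge t$ be dyadic with $u_t\le2u_{t'}$, and put $\Phi_s:=(\mathcal K_{t'}\mathcal K_s^{-1})^{1/2}$ on functions of mean zero. By (11), $\|\Phi_s\|\le1$ for $s\le t'$, and $\|\Phi_t^{-1}\|\le\sqrt2$. Lemma 3 and $\partial_s\mathcal K^{-1}=u^{-2}$ give

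$$d(\Phi\tilde\Delta\Phi)=\Phi\big(-u^{-2}\tilde\Delta\mathcal K\tilde\Delta+\tilde{\mathcal R}\big)\Phi\,ds-\int\Phi\tilde X_a\Phi\,dW_s(da).\tag{18}$$

The terms linear in $\tilde\Delta$ have cancelled.

If $\langle g,\mathcal Kg\rangle\le1$, then (A3) and (10) give $\|[g,G]\|_{\rm HS}\le2/u$. The formula for $\mathcal R$ therefore yields $\|\tilde{\mathcal R}\|\le Cl^{-1/3}/u$. The quadratic term in (18) has norm at most $l^{-2/5}/u$. The total drift is thus at most $C\lambda l^{-1/3}$.

To bound the martingale, let $f,g$ be real, of mean zero, and normalized as in (13). Put $F:=[g,G]G^*$. Then

$$\langle f,X_ag\rangle=2u^2\operatorname{Re}\int\overline{G(x,a)}f(x)F(x,a)\,dx.$$

Splitting $f$ according to (13), we find

$$\int\sup_f|\langle f,X_ag\rangle|^2da\le Cu^3\Big(\frac\lambda l\|F\|_{\rm HS}^2+\iint T(x,a)|F(x,a)|^2\Big).$$

Here $\|F\|_{\rm HS}^2\le Cu^{-4}$. By Hölder's inequality, (A2) and (15),

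$$\int T(x,a)|F(x,a)|^2da\le C\sqrt\mu\,u^{-2}\int|[g,G](x,y)|^2dy.$$

The double integral is therefore at most $C\sqrt\mu\,u^{-4}$, and

$$\Big\|\int\tilde X_a^*\tilde X_a\,da\Big\|\le C\sqrt\mu/u.$$

The second formula for $X_a$ gives the same bound for $\int\tilde X_a\tilde X_a^*\,da$.

Lemma 2 requires a finite dimension. Let $Q$ project onto the modes $|k|\le L^{C_0}$, and note that $Q$ commutes with $\Phi$. Compressing (18) by $Q$ gives

$$\|Q\tilde\Delta_tQ\|\le C\lambda l^{-1/3}+C\lambda^{5/2}\mu^{1/4}=o(l^{-1/5}).$$

For the other modes, write

$$\Delta g=u\varepsilon g^>+\big(u\varepsilon g^<-u^2(T-\Theta)g\big).$$

The first term has $L^2$ norm at most $Cl^{-1/3}\sqrt u$. The gradient of the second has $L^2$ norm at most $L^C$. If $C_0$ is large, its projection by $1-Q$ thus has norm at most $L^{-2}$. Since $\mathcal K\ge cu$ on the range of $1-Q$, we obtain $\|(1-Q)\tilde\Delta\|\le Cl^{-1/3}$. The same bound holds for $\tilde\Delta^\top$. This improves (A3).

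*Step 3: the estimate (A4).* By (7),

$$dT^+(x,y)=(T^+)^2(x,y)\,dt+(GYG)(x,y)G(y,x)+G(x,y)(GYG)(y,x).$$

Schur's test and the Cauchy–Schwarz inequality bound the operator norm of the terms containing $\delta$ by $Cl^{-1/3}u^{-2}$.

The martingale acts on the span of the products $\varphi\bar\varphi'$ with $\varphi,\varphi'\in\operatorname{Ran}P$, which has dimension at most $L^4$. Its coefficients are, up to sign, the sum of $Z_a:=h_aG^\top h_a'$ and its transpose. Here $h_a:=G(\cdot,a)$ and $h_a':=G(a,\cdot)$ act by multiplication. By (A2) and (15), $\|G^\top h_a'\|^2\le C\sqrt\mu\,u^{-2}$. Hence

$$\int Z_aZ_a^*\,da\le C\sqrt\mu\,u^{-2}\int|h_a|^2da\le C\sqrt\mu\,u^{-3},$$

and likewise for $Z_a^*Z_a$. By Lemma 2, the martingale has norm at most $C\lambda^2\mu^{1/4}/u$.

For $n_t:=\|T_t^+-\Theta_t^+\|$ we obtain, using $\|\Theta^+\|\le C$ and (A4) in the quadratic term,

$$n_t\le C\int_0^tn_s\,ds+\frac C{u_t}\big(l^{-2/5}+l^{-1/3}+\lambda^2\mu^{1/4}\big).$$

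Gronwall's lemma gives $u_tn_t=o(l^{-1/5})$.

*Step 4: the diffusion profile and (A5).* Let $t'\ge t$ be dyadic, and let $\phi$ be real with $\|\phi\|_\infty\le1$ and $\|\nabla\phi\|_2\le C$. Put

$$\phi_s:=\frac{u_{t'}}{u_s}\big(1+(t'-s)\Theta_{t'}\big)\phi,\qquad 0\le s\le t'.$$

This is an average of translates of $\phi$, so it satisfies the same two bounds. Moreover, $\partial_s(u_s\phi_s)=-u_s\Theta_s\phi_s$. By (8), the function $J_s:=u_s(T_s\phi_s)(x)$ obeys

$$dJ=u\big(T(T-\Theta)\phi_s\big)(x)\,ds+2u\operatorname{Re}\big(GYG\phi_sG^*\big)(x,x).$$

Up to a negligible error, $J_0=u_{t'}(\Theta_{t'}\phi)(x)$.

By (A3) and (11), $\|\Delta\phi_s\|_2\le Cl^{-1/5}\sqrt{ul}$. With (16) and (A2), the first drift term is therefore at most

$$\frac Cu\big(l^{-1/3}+l^{-1/5}\sqrt{l\mu}\big)\le\frac Cu\,l^{-7/40}.$$

The drift term containing $\delta$ is at most $Cl^{-1/3}/u$. By (A2) and (15), the quadratic variation grows at a rate of at most

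$$4u^2\int T(x,a)\,|(G\phi_sG^*)(a,x)|^2da\le C\sqrt\mu/u.$$

Lemma 2 now gives

$$\big|u_t(T_t\phi_t)(x)-u_{t'}(\Theta_{t'}\phi)(x)\big|\le C\lambda l^{-7/40}+C\lambda^{5/2}\mu^{1/4}=o(l^{-1/6}).\tag{19}$$

For $t=t'=t_*$, this is the last assertion of the proposition.

To improve (A5), take $u_t\le2u_{t'}$ and $\phi(y):=\min(1,|x-y|^2/\rho_{t'}^2)$. Then $\phi_t\ge\phi/2\ge0$, and $\phi_t(y)\ge1/4$ for $|x-y|>\rho_t$. The second moment of $u_{t'}\Theta_{t'}$ is at most $4\mathsf D/u_{t'}$, so $u_{t'}(\Theta_{t'}\phi)(x)\le Cl^{-1/10}$. Hence (19) and its counterpart for $G^*$ bound the left-hand side of (A5) by $Cl^{-1/10}$.

*Step 5: the estimate (A1).* By (A2), $T^2(x,y)\le\mu/u$. Thus (17) gives $|M_t(x,y)|\le C\lambda^3\sqrt\mu$. On the diagonal, (17) reads

$$\delta_t=\delta_0+M_t(\cdot,\cdot)+\int_0^tT_s^+\delta_s\,ds.\tag{20}$$

We have $|T^+|\le(T+T^\top)/2$ pointwise, and hence $\|T^+\|_{L^\infty\to L^\infty}\le(1+Cl^{-1/3})/u$. Put $t_0:=1-l^{-1/10}$. For $t\le t_0$, Gronwall's lemma gives

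$$\|\delta_t\|_\infty\le C\lambda^3\sqrt\mu\,l^{1/10}=C\lambda^3l^{-3/8}.$$

For later times we use a cancellation in two successive steps. We claim that

$$\|T_s^+T_{s'}^+\|_{L^\infty\to L^\infty}\le\frac{Cl^{-1/40}}{u_su_{s'}},\qquad t_0\le s'\le s\le t.\tag{21}$$

To see this, fix $x$ and split a function $h$ with $|h|\le1$ into its parts inside and outside the disk of radius $2\rho_s$ about $x$.

By (A4), $\|T_{s'}^+\|\le Cl^{-1/10}/u_{s'}$. The inner part therefore contributes at most

$$\|T_s^+(x,\cdot)\|_2\,\|T_{s'}^+\|\,C\rho_s\le C\sqrt{\frac\mu{u_s}}\;\frac{l^{-1/10}}{u_{s'}}\;l^{1/20}\sqrt{\frac l{u_s}}=\frac{Cl^{-1/40}}{u_su_{s'}}.$$

For the outer part, one of the two steps must be longer than $\rho_s\ge\rho_{s'}$. By (A5) and (9), this part contributes at most $Cl^{-1/20}/(u_su_{s'})$. This proves (21).

Now restart (20) at $t_0$ and iterate it once. Using (21) in the double integral, we obtain

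$$\|\delta_t\|_\infty\le C\lambda^4l^{-3/8}+C\lambda^2l^{-1/40}l^{-1/3}.$$

The same bound holds at all earlier times. Since $|(G\delta G)(x,y)|\le2\|\delta\|_\infty/u$, equation (17) yields

$$|G_t(x,y)-\zeta P(x,y)|\le C\lambda^5l^{-3/8}+C\lambda^3l^{-1/40}l^{-1/3}=o(l^{-1/3}).$$

All five estimates have been improved by a factor tending to zero. They therefore hold up to time $t_*$. ∎

## References

1. T. Ando and Y. Uemura, J. Phys. Soc. Jpn. **36**, 959 (1974).
2. F. Wegner, Z. Phys. B **51**, 279 (1983).
3. K. A. Benedict and J. T. Chalker, J. Phys. C **19**, 3587 (1986).
4. R. Salomon, Z. Phys. B **65**, 443 (1987).
5. B. Huckestein, Rev. Mod. Phys. **67**, 357 (1995).
6. T. Hupfer, H. Leschke, and S. Warzel, "Upper bounds on the density of states of single Landau levels broadened by Gaussian random potentials," J. Math. Phys. **42**, 5626 (2001).
7. T. C. Dorlas, N. Macris, and J. V. Pulé, Helv. Phys. Acta **68**, 329 (1995).
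8. F. Germinet, A. Klein, and J. H. Schenker, "Dynamical delocalization in random Landau Hamiltonians," Ann. Math. **166**, 215 (2007).
9. F. Germinet, A. Klein, and B. Mandy, "Delocalization for random Landau Hamiltonians with unbounded random variables," arXiv:0902.4300.
10. L. Erdős, M. Salmhofer, and H.-T. Yau, Acta Math. **200**, 211 (2008).
11. A. Black, R. Drogin, and F. Hernández, "Self-consistent equations and quantum diffusion for the Anderson model," preprint (2025).
12. M. Disertori, H. Pinson, and T. Spencer, Commun. Math. Phys. **232**, 83 (2002); M. Disertori and M. Lager, Ann. Henri Poincaré **18**, 2367 (2017).
13. H.-T. Yau and J. Yin, "Delocalization of one-dimensional random band matrices," arXiv:2501.01718.
14. S. Dubova, K. Yang, H.-T. Yau, and J. Yin, "Delocalization of two-dimensional random band matrices," arXiv:2503.07606.
15. OpenAI, "Pure-point spectrum for the two-dimensional Anderson model at every positive disorder," preprint, github.com/openai/math (2026).
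16. OpenAI, "Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three," preprint, github.com/openai/math (2026).
17. P. von Soosten and S. Warzel, "Random characteristics for Wigner matrices," Electron. Commun. Probab. **24**, no. 75 (2019).
18. F. Constantinescu, J. Fröhlich, and T. Spencer, J. Stat. Phys. **34**, 571 (1984).
19. S. Thangavelu, *Lectures on Hermite and Laguerre Expansions* (Princeton University Press, Princeton, 1993).
20. M. Aizenman and G. M. Graf, J. Phys. A **31**, 6783 (1998).
21. J. A. Tropp, Electron. Commun. Probab. **16**, 262 (2011); E. Bacry, S. Gaïffas, and J.-F. Muzy, Probab. Theory Relat. Fields **170**, 525 (2018).
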